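\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\def\theenumi{\roman{enumi}}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cR}{\mathcal R}

\begin{document}

\title[Unimodular zeros and $L^1$ estimates]{Unimodular zeros of reciprocal Littlewood polynomials and $L^1$ estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\subsection{Unimodular zeros}
Let $P(z)=\sum_{j=0}^n a_jz^j$ be a Littlewood polynomial, meaning that all $a_j=\pm1$, and assume that it is reciprocal, that is $a_j=a_{n-j}$. We study
\begin{equation}
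U(n)=\min_P\#\{z: |z|=1,\ P(z)=0\}
\end{equation}
where the minimum is over all such polynomials of degree $n$.

The lower bounds known to us are constants. Drungilas \cite{Dr} showed that, counted with multiplicity, there are at least five unimodular zeros for odd $n\geq7$ and at least four for even $n\geq14$. The basic question is whether the number of unimodular zeros must tend to infinity with the degree. To our knowledge this has remained open, and we settle it here.

\begin{theorem}\label{thm U}
For all sufficiently large $n$,
\begin{equation}
U(n)\geq \frac{(\log n)^{1/3}}{(\log\log n)^{3}}
\end{equation}
\end{theorem}

Our method also applies to Problem 22 of Littlewood's collection \cite{Li}, which asks how few real zeros a sum of $N$ cosines with distinct integer frequencies can have. The best previous lower bound that we know is $(\log\log N)^{1-o(1)}$, due to Bedert \cite{Be}. We improve it exponentially.

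\begin{theorem}\label{thm cos}
Let $A$ be a set of $N$ integers, with $N$ large. The number of sign changes of $\sum_{a\in A}\cos a\theta$ in a period is
\begin{equation}
\gg \Big(\frac{\log N}{\log\log N}\Big)^{1/2}
\end{equation}
\end{theorem}

We do not determine the true order of growth in either problem. In \S~\ref{sec exceptions} we show that Theorem~\ref{thm U} is false if just two of the coefficients are allowed to equal $2$.

\subsection{Relation with $L^1$ estimates}
Our starting point is the way Bourgain and Rudnick \cite{BR} count zeros of a toral eigenfunction $f$ on a curve, itself a descendant of the Hardy--Littlewood method for the zeta function. They take a partition of unity $\{\tau_j\}$ and note that $\int|f|\tau_j=|\int f\tau_j|$ unless $f$ changes sign on the support of $\tau_j$. The right side is small by oscillation, so a lower bound for the $L^1$ norm forces many sign changes.

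They control the pieces containing a sign change by an $L^2$ bound. That is of no use for us, since almost all of the $L^2$ mass may sit at the sign changes. Instead we suppress those pieces by multiplying by an integer polynomial which is small there. In \S~\ref{sec L1} we show

\begin{theorem}\label{thm L1}
Let $N$ be large, and let $f(\theta)=\sum c_ke^{ik\theta}$ be a nonzero real-valued trigonometric polynomial with at most $N$ terms, with $c_k\in\Z$ and $|c_k|\leq2$. Suppose that $f$ has fewer than $d$ sign changes in a period, where $d\leq\log N$. Then there is $R\in\Z[z]$ with $R(0)\neq0$, of degree $1\leq D\ll d\log\log N$, such that
\begin{equation}
\int_0^{2\pi}|R(e^{i\theta})f(\theta)|\,d\theta\ll d(\log\log N)^2
\end{equation}
\end{theorem}

The product $Rf$ still has integer coefficients. Lower bounds for the $L^1$ norm then show that $c_k$ obeys a linear recurrence outside a small exceptional set, see \S~\ref{sec X}. From this we deduce Theorem~\ref{thm cos} in \S~\ref{sec cos}.

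For Theorem~\ref{thm U} we compare the central block of coefficients with the top block. A local version of Fej\'er's inequality, proved in \S~\ref{sec Fejer}, says that if there are few zeros then the central block has more than twice the $\ell^2$ norm of the top one. In \S~\ref{sec U} we check that coefficients $\pm1$ do not permit this.

\subsection{Prior results}
That a reciprocal Littlewood polynomial has at least one unimodular zero is shown in \cite{KM} and \cite{Me}. Mukunda \cite{Mu} found three when the degree is odd and at least three.

For cosine sums, Littlewood suggested that there are at least about $N$ zeros. Borwein, Erd\'elyi, Ferguson and Lockhart \cite{BEFL} disproved this, and examples with $O((N\log N)^{2/3})$ zeros were given in \cite{JS} and \cite{K2}. Following work of Borwein and Erd\'elyi \cite{BE}, Erd\'elyi \cite{E1} and Sahasrabudhe \cite{Sa} proved that the number of zeros tends to infinity. The bounds in \cite{Sa} and \cite{E2} are powers of $\log\log\log N$. These papers and \cite{Be} treat any finite set of integer coefficients, with bounds in terms of quantities such as $|P(1)|$. They cannot yield Theorem~\ref{thm U}, which fails for the coefficient set $\{-1,1,2\}$.

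Two of our ideas come from this line of work: that few zeros force the coefficients to be piecewise periodic, and that the solution of Littlewood's $L^1$ conjecture is relevant to this. The gain in Theorem~\ref{thm L1} comes from asking only that $R$ be small at the sign changes, so that the box principle provides an $R$ of low degree and small size.

\section{Sign changes and the $L^1$ norm: Proof of Theorem~\ref{thm L1}}\label{sec L1}

\subsection{Notation}
Unless limits are shown, integrals and norms are taken on $\TT=\R/2\pi\Z$ with respect to $d\theta/2\pi$. All implied constants are absolute. We put $\|\phi\|_A=\sum_k|\hat\phi(k)|$. Since $|c_k|\leq2$,
\begin{equation}\label{test}
\Big|\int f\phi\Big|\leq2\|\phi\|_A
\end{equation}
For Lipschitz $\phi$ and $0<\eta\leq\pi$, applying Cauchy--Schwarz to $|k|\leq1/\eta$ and to $|k|>1/\eta$ gives $\|\phi\|_A\ll\eta^{-1/2}\|\phi\|_2+\eta^{1/2}\|\phi'\|_2$. In particular, if $\phi\ll a$, $\phi'\ll a/\eta$ and the support of $\phi$ has measure $O(m\eta)$, then
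\begin{equation}\label{wiener}
\|\phi\|_A\ll a\sqrt m
\end{equation}

Let $\cZ\subset\TT$ consist of $0$ and the sign changes of $f$, so that $\#\cZ\leq d$. Let $\delta(\theta)$ be the distance from $\theta$ to $\cZ$, and set $L=\log\log N$.

\subsection{The mass of $f$}
\begin{lemma}\label{lem mass}
We have $\|f\|_1\ll d\log N$, and for $0<\eta\leq\pi$,
\begin{equation}\label{shell}
\int_{\{\eta<\delta\leq2\eta\}}|f|\ll\sqrt d
\end{equation}
\end{lemma}
\begin{proof}
On each arc $I$ of $\TT\setminus\cZ$ we have
$$\int_I|f|=\Big|\int_If\Big|\ll1+\sum_{k\neq0}\frac{|c_k|}{|k|}\ll\log N$$
which gives the first claim.

For the second, fix a Lipschitz function $0\leq\tau\leq1$ which equals $1$ on $[1,2]$ and is supported in $[1/2,3]$. On each arc put $\phi=\pm\tau(\delta/\eta)$, with the sign of $f$ on that arc. Then $\phi$ is Lipschitz, $\phi'\ll1/\eta$, and the support of $\phi$ has measure $O(d\eta)$. The left side of \eqref{shell} is at most $\int f\phi$, which is $O(\sqrt d)$ by \eqref{test} and \eqref{wiener}.
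\end{proof}

\subsection{A multiplier which is small at the sign changes}
\begin{lemma}\label{lem R}
There is $R\in\Z[z]$ with $R(0)\neq0$, of degree $1\leq D\ll dL$, such that $\max_{|z|=1}|R(z)|\ll\sqrt d\,L$ and $|R(e^{i\theta})|\leq1/\log N$ for all $\theta\in\cZ$.
\end{lemma}
\begin{proof}
Let $H=\lceil CdL\rceil$, where $C$ is a large constant. For large $N$ we have $H\leq(\log N)^2$. By the theorem of Salem and Zygmund \cite{SZ}, at least half of the $2^H$ polynomials $\sum_{m<H}\pm z^m$ are $O(\sqrt{H\log H})=O(\sqrt d\,L)$ on the unit circle.

The real and imaginary parts of the values of such a polynomial at the points $e^{i\theta}$, $\theta\in\cZ$, form a vector in $[-H,H]^{2\#\cZ}$. Cover this box by at most $(2H\log N+1)^{2d}\leq e^{8dL}$ cubes of side $1/\log N$. If $C$ is large, two of our polynomials fall in the same cube. Take half their difference, and divide by a power of $z$ to make the constant term nonzero. The result is not constant, because its value at $z=1$ has modulus less than $1$.
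\end{proof}

By Bernstein's inequality,
$$|R(e^{i\theta})|\ll\frac1{\log N}+\sqrt d\,L\min(1,D\delta(\theta))$$
Summing \eqref{shell} over dyadic $\eta$ gives $\int|f|\min(1,D\delta)\ll\sqrt d\log(2D)\ll\sqrt d\,L$. Together with $\|f\|_1\ll d\log N$, this gives $\int|Rf|\ll d+dL^2$, which proves Theorem~\ref{thm L1}. \qed

\section{The exceptional set}\label{sec X}

\subsection{Size and location}
Let $f$ and $R=\sum_{m=0}^Dr_mz^m$ be as in Theorem~\ref{thm L1}. Put $u(\theta)=R(e^{i\theta})f(\theta)$ and $B=d(\log\log N)^2$, so that $\|u\|_1\ll B$. The exceptional set is
\begin{equation}
\cX=\{k\in\Z:\hat u(k)\neq0\},\qquad\hat u(k)=\sum_{m=0}^Dr_mc_{k-m}\in\Z
\end{equation}

McGehee, Pigno and Smith \cite{MPS}, and independently Konyagin \cite{K1}, proved Littlewood's $L^1$ conjecture. In the form given in \cite{MPS}, a trigonometric polynomial with $K$ nonzero coefficients, each of modulus at least $1$, has $L^1$ norm $\gg\log K$. Hence
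\begin{equation}\label{size X}
\log\#\cX\ll B
\end{equation}
The next lemma is a standard use of lacunary series.

\begin{lemma}\label{lem scales}
For any $x\in\Z$, there are $O(B^3)$ integers $j\geq0$ such that $2^j\leq|k-x|<2^{j+1}$ for some $k\in\cX$.
\end{lemma}
\begin{proof}
Choose one such $k_j$ for each of these $j$. Keeping at least a quarter of them, say $m$ in all, we may assume that the $k_j-x$ have the same sign and the $j$ have the same parity. The numbers $|k_j-x|$ then grow by a factor of at least $2$. By Zygmund's inequality for lacunary series \cite[Ch.~V, \S8]{Zy}, the function $\phi=\sum_j\operatorname{sgn}(\hat u(k_j))e^{ik_j\theta}$ satisfies $\|\phi\|_p\ll\sqrt{pm}$ for all $p\geq2$.

Take $p=B$. Since $\|u\|_\infty\leq\#\cX\,\|u\|_1$, it follows from \eqref{size X} that $\|u\|_{p'}\leq\|u\|_1(\#\cX)^{1/p}\ll B$. Therefore
$$m\leq\int u\bar\phi\leq\|u\|_{p'}\|\phi\|_p\ll B\sqrt{Bm}$$
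and so $m\ll B^3$.
\end{proof}

\subsection{Regular intervals}
We call an interval of integers \emph{regular} if it does not meet $\cX$.

\begin{lemma}\label{lem regular}
Let $I$ be a regular interval.
\begin{enumerate}
\item If $c_k=0$ for $D$ consecutive $k\in I$, then $c_k=0$ throughout $I$.
\item If $\#I>5^D+D$, there is $1\leq q\leq5^D$ such that $c_{k+q}=c_k$ whenever $k,k+q\in I$.
\end{enumerate}
\end{lemma}
\begin{proof}
Any $D+1$ consecutive terms with indices in $I$ satisfy $\sum_mr_mc_{k-m}=0$. Since $r_0r_D\neq0$, this recurrence can be run in both directions, which gives (i).

Among the first $5^D+1$ blocks of $D$ consecutive terms, two are equal, say at distance $q$. The sequence $c_{k+q}-c_k$ satisfies the same recurrence on $I\cap(I-q)$ and has $D$ consecutive zeros. This gives (ii).
\end{proof}

\section{Proof of Theorem~\ref{thm cos}}\label{sec cos}

\subsection{Overview}
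Let $f=2\sum_{a\in A}\cos a\theta$. Its coefficients lie in $\{0,1,2\}$, and between $N$ and $2N$ of them are nonzero. Let $d-1$ be the number of sign changes. We may assume that $d\leq\sqrt{\log N}$. Then the results of \S~\ref{sec X} apply with $2N$ in place of $N$, and $B=o(\log N)$.

For $I=[x,y)\subset\R$, let $\mu(I)$ be the mean of the step function $c_{\lfloor t\rfloor}$ over $I$. For $j\geq0$ set
\begin{equation}
h_j=\sup_{x\in\R}\big|\mu([x,x+2^j))-\mu([x+2^j,x+2^{j+1}))\big|
\end{equation}
We will prove that
\begin{equation}\label{haar}
\sum_{j\geq0}h_j\ll d
\end{equation}
and that
\begin{equation}\label{branch}
\#\Big\{j:h_j>\frac1{4D}\Big\}\gg\log N
\end{equation}
Together these give $\log N\ll dD\ll d^2\log\log N$, which is Theorem~\ref{thm cos}.

\subsection{Proof of \eqref{haar}}
The difference in the definition of $h_j$ is linear in $x$ between consecutive integers, so we may take $x\in\Z$. It then equals $\int f(\theta)e^{-ix\theta}m_j(\theta)$, where
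\begin{equation}\label{mj}
m_j(\theta)=(1-e^{-i2^j\theta})\cdot2^{-j}\sum_{k=0}^{2^j-1}e^{-ik\theta}
=2^{-j}\,\frac{(1-e^{-i2^j\theta})^2}{1-e^{-i\theta}}
\end{equation}

Fix a smooth even function $\varphi$ which is nonincreasing in $|\theta|$, equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. On $[-\pi,\pi]$ put $\varphi_{-1}=1$, and for $l\geq0$ put $\varphi_l(\theta)=\varphi(2^l\theta)$ and $\tau_l=\varphi_{l-1}-\varphi_l$. The $\tau_l\geq0$ form a partition of unity away from $\theta=0$, and $\tau_l$ is supported in $S_l=\{2^{-l}\leq|\theta|\leq2^{2-l}\}$.

On $S_l$ we have $m_j\ll2^{-|l-j|}$. Moreover, by \eqref{wiener},
$$\Big\|\frac{\tau_l}{1-e^{-i\theta}}\Big\|_A\ll2^l,\qquad\|(1-e^{-i2^j\theta})\tau_l\|_A\ll2^{j-l}$$
The two expressions in \eqref{mj} therefore give $\|m_j\tau_l\|_A\ll2^{-|l-j|}$.

Call $l$ bad if $S_l$ contains a sign change of $f$, and good otherwise. Put $\beta_l=1$ for bad $l$ and $\beta_l=\int|f|\tau_l$ for good $l$. Using \eqref{test} for the bad indices and the pointwise bound on $m_j$ for the good ones, we get
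\begin{equation}
h_j\ll\sum_l2^{-|l-j|}\beta_l
\end{equation}

There are $O(d)$ bad indices, and they divide the good ones into $O(d)$ runs. If all $l\in[l_1,l_2]$ are good then $f$, being even, keeps one sign on the union of these $S_l$. Hence
$$\sum_{l=l_1}^{l_2}\beta_l=\Big|\int f\,(\varphi_{l_1-1}-\varphi_{l_2})\Big|\ll1$$
by \eqref{test} and \eqref{wiener}. Thus $\sum_l\beta_l\ll d$, and \eqref{haar} follows. \qed

\subsection{Proof of \eqref{branch}}
Put $\alpha=1/(2D)$. Suppose that $I$ has integer length $|I|\geq2D$ and meets no cell $[k,k+1)$ with $k\in\cX$. By Lemma~\ref{lem regular}(i), either $\mu(I)=0$, or every $D$ consecutive cells in $I$ include one with $c_k\geq1$. In the second case the integral over $I$ is at least $|I|/D-1$. Hence for such $I$,
\begin{equation}\label{dichotomy}
\mu(I)=0\quad\text{or}\quad\mu(I)\geq\alpha
\end{equation}

By \eqref{size X} we have $\#\cX=N^{o(1)}$, so some regular interval contains at least $\sqrt N$ nonzero coefficients. Let $\sqrt N/2<2^J\leq\sqrt N$. By \eqref{dichotomy} there is an interval of length $2^J$ with mean at least $\alpha$. Sliding it to the right, where the mean is eventually $0$, we find one with mean exactly $\alpha/2$.

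Let $2D\leq2^{j_0}<4D$. Starting from this single interval, we construct for $j=J-1,\dots,j_0$ a family of disjoint intervals of length $2^j$. We give an interval of mean $\mu$ the weight
$$w(\mu)=\begin{cases}\sin(\pi\mu/\alpha),&0\leq\mu\leq\alpha\\0,&\mu>\alpha\end{cases}$$
so that the initial weight is $1$.

If $h_j\leq\alpha/2$, we replace each interval of length $2^{j+1}$ by its two halves. Their means are $\mu\pm m$ with $|m|\leq\alpha/4$. Since $w(t)\geq\sin(\pi t/\alpha)$ on $[0,2\alpha]$, we have for $0\leq\mu\leq\alpha$
$$w(\mu+m)+w(\mu-m)\geq2\cos(\pi m/\alpha)\,w(\mu)\geq\sqrt2\,w(\mu)$$
So the total weight grows by a factor of at least $\sqrt2$.

If $h_j>\alpha/2$, we replace each interval by one subinterval of half the length and the same mean. It exists by continuity, since $\mu$ lies between the means of the two halves. The total weight is unchanged.

Let $M$ be the left side of \eqref{branch}. The final family has total weight at least $2^{(J-j_0-M)/2}$. By \eqref{dichotomy}, each of its intervals of positive weight meets a cell of $\cX$, and a cell meets at most two of the intervals. Hence $2^{(J-j_0-M)/2}\leq2\#\cX$. By \eqref{size X}, this gives $M\geq J-j_0-O(B)\gg\log N$. \qed

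\section{A local form of Fej\'er's inequality}\label{sec Fejer}

\subsection{The statement}
A classical inequality of Fej\'er says that a nonnegative trigonometric polynomial $g$ of degree $n\geq1$ satisfies $2|\hat g(n)|\leq\hat g(0)$. We need a version for blocks of coefficients which allows some zeros.

Let $n$ be large, let $1\leq T\leq n^{3/5}$ be an integer, and put
\begin{equation}
\ell=\log n,\qquad Y=\ell^5T,\qquad r=\frac1{\ell^2T},\qquad\rho=\frac r\ell
\end{equation}
Let $g(\theta)=-i\sum_kb_ke^{ik\theta}$, where the $b_k=-b_{-k}$ are integers with $|b_k|\leq2$, and
\begin{equation}\label{gaps}
b_k=0\quad\text{for}\quad 2T\leq k\leq Y,\quad n-Y\leq k\leq n-2T,\quad k\geq n+2T
\end{equation}
For real $\theta$ we then have
\begin{equation}\label{blocks}
g=g_0+2\Re(e^{in\theta}g_1)+g_2
\end{equation}
where
$$g_0=-i\sum_{|k|<2T}b_ke^{ik\theta},\quad g_1=-i\sum_{|k|<2T}b_{n+k}e^{ik\theta},\quad g_2=-i\sum_{Y<|k|<n-Y}b_ke^{ik\theta}$$
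On the real line $g_0$ and $g_2$ are real, $|g_0|,|g_1|\leq8T$ and $|g_2|\leq4n$.

\begin{proposition}\label{prop Fejer}
Suppose that $g_1\not\equiv0$, and that every real interval of length $1/T$ contains at most $\ell$ distinct zeros of $g$. Then $\|g_0\|_2>2\|g_1\|_2$.
\end{proposition}

Assume the contrary. Then $\Psi=g_0^2-4|g_1|^2$ satisfies $\int\Psi\leq0$. It is a real trigonometric polynomial of degree less than $4T$ with integer coefficients.

\subsection{Choice of a point}
\begin{lemma}\label{lem point}
There is a real $\theta_0$ such that $g$ has no zeros in $I=[\theta_0-2r,\theta_0+2r]$, $g_1$ has no zeros in the complex disc $|\theta-\theta_0|\leq2r$, $|g_1(\theta_0)|\geq n^{-5}$, and one of the following holds:
\begin{itemize}
\item[(a)] $\Psi\leq-1/4$ on $I$;
\item[(b)] $\Psi\equiv0$, and either $g_2\equiv0$ or $|g_2(\theta_0)|\geq n^{-5}$.
\end{itemize}
\end{lemma}
\begin{proof}
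Suppose first that $\Psi\not\equiv0$, so that $\|\Psi\|_1\geq1$. Put
$$\Psi^*(\theta)=\max_{|t|\leq1/T}|\Psi'(\theta+t)|\leq\int_{-1/T}^{1/T}(T|\Psi'|+|\Psi''|)(\theta+t)\,dt$$
Bernstein's inequality in $L^1$ gives $\int\Psi^*\leq40T\|\Psi\|_1$. As $\int\Psi\leq0$, we get
$$\int\max(-\Psi,0)\geq\frac12\|\Psi\|_1\geq\int\Big(\frac14+\frac{\Psi^*}{160T}\Big)$$
So there is $\theta_1$ with $-\Psi(\theta_1)\geq\frac14+\Psi^*(\theta_1)/(160T)$. Consequently $\Psi\leq-1/4$ on the interval $J$ given by $|\theta-\theta_1|\leq1/(160T)$. In particular $|g_1|\geq1/4$ on $J$.

In the disc $|\theta-\theta_1|\leq2/T$ we have $g_1\ll T$. By Jensen's formula, $g_1$ has $O(\ell)$ zeros within distance $1/T$ of $\theta_1$. Consider the points of $J$ within $2r$ of one of these zeros, of a real zero of $g$, or of an endpoint of $J$. They form a set of measure $O(\ell r)=o(1/T)$, and any other point of $J$ satisfies (a) and the remaining conditions.

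Now suppose that $\Psi\equiv0$. In a period, $g$ has $O(\ell T)$ real zeros and $g_1$ has at most $4T$ complex zeros. The real points within $2r$ of these have measure $O(1/\ell)$. If $G$ is $g_1$ or $g_2$ and $G\not\equiv0$, then $iG$ has integer coefficients, so $\int\log|G|\geq0$ by Jensen's formula. Since $|G|\leq4n$, the set where $|G|<n^{-5}$ has normalized measure at most $\log(4n)/(5\log n)<1/4$. Hence a suitable $\theta_0$ exists.
\end{proof}

Replacing $g$ by $-g$ if needed, we assume from now on that $g>0$ on $I$.

\subsection{A grid adapted to the top block}
In the disc $|\theta-\theta_0|\leq2r$ the function $\log g_1$ is analytic, and its real part exceeds its value at $\theta_0$ by at most $O(\ell)$. By the Borel--Carath\'eodory inequality, $g_1'/g_1\ll\ell/r=Y/\ell^2$ for $|\theta-\theta_0|\leq r$. In this smaller disc define the analytic function
$$s(\theta)=n\theta+\frac1{2i}\Big(\log g_1(\theta)-\overline{\log g_1(\bar\theta)}\Big)$$
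It is real for real $\theta$, and $|s'-n|\leq Y/100$. Thus for $\theta=x+iy$,
\begin{equation}\label{s linear}
|s(x+iy)-s(x)-iny|\leq Y|y|/100
\end{equation}
For real $\theta$, the decomposition \eqref{blocks} becomes
\begin{equation}\label{g cos}
g=g_0+2|g_1|\cos s+g_2
\end{equation}

Choose real $x_-<\theta_0<x_+$ with $r/4\leq|x_\pm-\theta_0|\leq r/2$ and $s(x_\pm)\in2\pi\Z$. Let $\cR$ be the rectangle $x_-\leq x\leq x_+$, $|y|\leq\rho$. By \eqref{s linear}, the zeros $\xi_j$ of $1+e^{is}$ in $\cR$ are real. They are simple and their spacing is $\asymp1/n$.

On $\partial\cR$ we have
\begin{equation}\label{boundary}
|1+e^{is}|\gg\max(1,|e^{is}|),\qquad|1+\cos s|\gg e^{|\Im s|}
\end{equation}
The first bound is clear if $|\Im s|\geq1$. Otherwise $n|y|\leq2$, so $\theta$ lies on a vertical side and $\Re s$ is within $1$ of $2\pi\Z$; thus $\Re e^{is}\geq0$. The second bound follows from $1+\cos s=\frac12e^{-is}(1+e^{is})^2$.

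Let $\omega(\theta)=\exp(-(\theta-\theta_0)^2/\rho^2)$ and $\epsilon=e^{-\ell^2/20}$. Note that $n^C\sqrt\epsilon\to0$ for every fixed $C$. On the horizontal sides of $\cR$ we have $|\omega|\leq e$ and $Y|y|=\ell^2$, while on the vertical sides $|\omega|\leq e^{1-\ell^2/16}$. Hence
\begin{equation}\label{omega}
|\omega(\theta)|e^{-Y|y|/2}\ll e^{-\ell^2/16},\qquad\theta\in\partial\cR
\end{equation}

\begin{lemma}\label{lem grid}
For every $j$,
\begin{equation}\label{grid bound}
0\leq2|g_1(\xi_j)|-g_0(\xi_j)<g_2(\xi_j)\ll\frac{n\epsilon}{\omega(\xi_j)}
\end{equation}
\end{lemma}
\begin{proof}
The first inequality holds because $\Psi\leq0$ on $I$. The second follows from \eqref{g cos}, as $g(\xi_j)>0$ and $\cos s(\xi_j)=-1$.

Let $g_2^+$ be the part of $g_2$ with positive frequencies. For $Y<k<n-Y$, \eqref{s linear} and \eqref{boundary} give $e^{ik\theta}/(1+e^{is})\ll e^{-Y|y|/2}$ on $\partial\cR$. By \eqref{omega}, the integral of $\omega g_2^+/(1+e^{is})$ around $\partial\cR$ is $O(\epsilon)$. Its residue at $\xi_j$ is $i\omega(\xi_j)g_2^+(\xi_j)/s'(\xi_j)$. Since $g_2=2\Re g_2^+$ on the real line, we obtain
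$$\sum_j\frac{\omega(\xi_j)}{s'(\xi_j)}\,g_2(\xi_j)\ll\epsilon$$
All the terms are positive and $s'\asymp n$, which gives the last inequality in \eqref{grid bound}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop Fejer}}
Let $\xi$ be the grid point closest to $\theta_0$. Then $|\xi-\theta_0|\ll1/n$, so $\omega(\xi)\gg1$ and $|g_1(\xi)|\gg n^{-5}$. By Lemma~\ref{lem grid},
\begin{equation}\label{nearly equal}
2|g_1(\xi)|-g_0(\xi)\ll n\epsilon
\end{equation}
In case (a) of Lemma~\ref{lem point} this is impossible, because
$$2|g_1(\xi)|-|g_0(\xi)|=\frac{-\Psi(\xi)}{2|g_1(\xi)|+|g_0(\xi)|}\gg\frac1T$$

In case (b) we have $g_0=\pm2|g_1|$ on $I$ with a fixed sign, and \eqref{nearly equal} forces the plus sign. Thus $g=g_0\cdot(1+\cos s)+g_2$ near the grid, so that $g(\xi_j)=g_2(\xi_j)$ and $g'(\xi_j)=g_2'(\xi_j)$. In particular $g_2\not\equiv0$, and therefore $|g_2(\theta_0)|\geq n^{-5}$.

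Since $g>0$ on $I$ and $g''\ll n^3$, Taylor's formula gives $|g'(\xi_j)|\leq g(\xi_j)/t+O(n^3t)$ for $0<t\leq r$. Taking $t=\sqrt\epsilon$ and using \eqref{grid bound}, we get
\begin{equation}\label{double}
\omega(\xi_j)\big(|g_2(\xi_j)|+|g_2'(\xi_j)|\big)\ll n^3\sqrt\epsilon
\end{equation}

One of the two points $\theta_0\pm n^{-8}$, call it $\theta_*$, is at distance at least $n^{-8}$ from every $\xi_j$. As $g_2'\ll n^2$, we have $|g_2(\theta_*)|\gg n^{-5}$. Consider
$$\frac1{2\pi i}\oint_{\partial\cR}\frac{\omega(\theta)g_2(\theta)}{(\theta-\theta_*)(1+\cos s(\theta))}\,d\theta$$
By \eqref{s linear} and \eqref{boundary}, $g_2/(1+\cos s)\ll ne^{-Y|y|/2}$ on $\partial\cR$. Also $|\theta-\theta_*|\geq\rho\geq1/n$ there. So by \eqref{omega} the integral is $O(\epsilon)$.

The residue at $\theta_*$ has modulus $\gg n^{-5}$. At the double pole $\xi_j$, write $1+\cos s=(\theta-\xi_j)^2v(\theta)$. Then $v(\xi_j)=s'(\xi_j)^2/2\asymp n^2$ and $v'(\xi_j)=s'(\xi_j)s''(\xi_j)/2\ll n^3$, by Cauchy's estimate for $s''$. Moreover $\omega'(\xi_j)/\omega(\xi_j)\ll n$. The residue at $\xi_j$ is therefore at most $n^{O(1)}$ times the left side of \eqref{double}. There are $O(n)$ grid points, so the residue theorem gives $n^{-5}\ll n^{O(1)}\sqrt\epsilon$, a contradiction. \qed

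\section{Proof of Theorem~\ref{thm U}}\label{sec U}

\subsection{Finding the gaps}
Let $P$ be a reciprocal Littlewood polynomial of large degree $n$, and put $\ell=\log n$. Suppose that $P$ has fewer than $\ell^{1/3}/(\log\ell)^3$ distinct unimodular zeros. Write
\begin{equation}
f(\theta)=e^{-in\theta}P(e^{2i\theta})=\sum_kc_ke^{ik\theta}
\end{equation}
Then $c_k=c_{-k}$, with $c_k=\pm1$ when $|k|\leq n$ and $k\equiv n\bmod2$, and $c_k=0$ otherwise. The function $f$ has $O(\ell^{1/3}/(\log\ell)^3)$ zeros in a period. We apply \S~\ref{sec X} with $N=n+1$, and obtain
$$5^D=n^{o(1)},\qquad B^3\ll\ell/(\log\ell)^3$$

There are $\gg\ell/\log\ell$ disjoint ranges $[X_0,\ell^6X_0]$ with $n^{1/4}\leq X_0\leq n^{1/2}$, and a dyadic interval meets at most two of them. By Lemma~\ref{lem scales} with $x=0$ and $x=n$, we may choose $X_0$ so that the integers in
$$I_1=[X_0,\ell^6X_0],\qquad I_2=[n-\ell^6X_0,\,n-X_0]$$
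form regular intervals. By Lemma~\ref{lem regular}(ii), $c_k$ is periodic on each of them, with a common even period $q\leq2\cdot25^D\leq X_0$.

Let $X$ be a multiple of $q$ in $[X_0,2X_0]$. Put $T=2X$ and
\begin{equation}
g(\theta)=2f(\theta)\sin T\theta=-i\sum_kb_ke^{ik\theta},\qquad b_k=c_{k-T}-c_{k+T}
\end{equation}
If $2T\leq k\leq Y=\ell^5T$, then both $k\pm T$ lie in $I_1$. If $n-Y\leq k\leq n-2T$, then both lie in $I_2$. Since $q$ divides $2T$, condition \eqref{gaps} holds.

An interval of length $1/T$ contains at most one zero of $\sin T\theta$, and hence at most $\ell$ zeros of $g$. By Proposition~\ref{prop Fejer}, Theorem~\ref{thm U} will follow once we show that
\begin{equation}\label{energy}
\|g_0\|_2^2\leq4T\leq4\|g_1\|_2^2
\end{equation}

\subsection{Proof of \eqref{energy}}
For $-T<k\leq T$ we have $b_{n+k}=c_{n+k-T}$. Exactly $T$ of these numbers are nonzero, so $\|g_1\|_2^2\geq T$.

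Let $p(k)$ be the $q$-periodic sequence on $\Z$ which agrees with $c_k$ on $I_1$. It equals $\pm1$ for $k\equiv n\bmod2$ and vanishes otherwise. For $|j|<T$ we have $2T+j\in I_1$, so $b_{T+j}=c_j-p(j)$. Hence
\begin{equation}\label{g0 norm}
\frac12\|g_0\|_2^2=(c_0-p(0))^2+\sum_{0<j<2X}t_j,\qquad t_j=(c_j-p(j))^2+(c_j-p(-j))^2
\end{equation}
Only indices $j\equiv n\bmod2$ contribute, and $c_j=p(j)$ for $X\leq j<2X$.

We pair each such $j\in[0,X)$ with $j+X$, recalling that $q$ divides $X$. There are three cases.
\begin{itemize}
\item If $j>0$ and $p(-j)=-p(j)$, then $t_j=t_{j+X}=4$.
\item If $j>0$ and $p(-j)=p(j)$, then $t_j\leq8$ and $t_{j+X}=0$.
\item If $j=0$, then the first term of \eqref{g0 norm} is at most $4$, and $t_X=0$.
\end{itemize}
Each of the $X/2$ pairs thus contributes at most $8$. So $\|g_0\|_2^2\leq8X=4T$, which proves \eqref{energy} and Theorem~\ref{thm U}. \qed

\section{Exceptions}\label{sec exceptions}

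\subsection{Changing two coefficients}
The following example is known from the work on Littlewood's problem, see \cite{E1} and \cite{Sa}. By telescoping,
\begin{equation}
F_m(\theta):=\sum_{k=0}^{2m}(-1)^k\cos(2k+1)\theta=\frac{1+\cos(4m+2)\theta}{2\cos\theta}
\end{equation}
Here $2F_m(\theta)=e^{-in\theta}P(e^{2i\theta})$ for a reciprocal Littlewood polynomial $P$ of degree $n=4m+1$. The function $F_m$ has $4m$ double zeros in a period but only two sign changes. So Theorem~\ref{thm U}, unlike Theorem~\ref{thm cos}, cannot be stated for sign changes. For this example both inequalities in \eqref{energy} are equalities, which is why case (b) of Lemma~\ref{lem point} has to be treated.

Now add $\cos\theta$. Since
$$2\cos\theta\,\big(F_m(\theta)+\cos\theta\big)=1+\cos(4m+2)\theta+2\cos^2\theta$$
the sum vanishes only where $\cos\theta=0$. Thus if we change the two middle coefficients of $P$ from $1$ to $2$, we get reciprocal polynomials of arbitrarily large degree whose only unimodular zero is $z=-1$.

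\subsection{Slowly growing coefficients}
Belov and Konyagin \cite{BK} constructed nonnegative cosine polynomials whose coefficients are nonnegative integers, with sum at least $N$ and constant term $O((\log N)^3)$. By nonnegativity, all the coefficients are then $O((\log N)^3)$. These polynomials have no sign changes. So a proof of a bound larger than every power of $\log N$ in Theorem~\ref{thm cos} could not extend to such coefficients with only a polynomial loss in their size.

\end{document}
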